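\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\C\mathrm{P}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\arsinh}{arsinh}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[The Hofer-Zehnder conjecture on the projective plane]
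{A counterexample to the Hofer-Zehnder conjecture on the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth autonomous Hamiltonian on $\CP^2$ whose time-one map has
exactly five periodic points, all of them fixed. The Hofer-Zehnder conjecture,
in its original form, thus fails in the lowest dimension not covered by Franks'
theorem, and the homology count in Shelukhin's theorem cannot be replaced by
the number of fixed points. The construction is local and applies to every
weighted projective space of complex dimension at least two.
\end{abstract}
\maketitle

\section{Introduction}

This article is about the periodic points of Hamiltonian diffeomorphisms of the
complex projective plane. By the Fortune-Weinstein theorem \cite{For85}, a
Hamiltonian diffeomorphism of $\CP^d$ has at least $d+1$ fixed points,
degenerate or not. A generic rotation has $d+1$ fixed points and no other
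periodic point. Hofer and Zehnder conjectured that a Hamiltonian diffeomorphism
with more fixed points than the Arnol'd conjecture requires has infinitely many
periodic points \cite[p.~263]{HZ94}. On $\CP^d$ this has a clear meaning:
$d+2$ fixed points should force infinitely many periodic points. For $d=1$ it
is a theorem of Franks \cite{Fra92,Fra96}, which needs no assumption on the
fixed points. We show that it is false for $d=2$.

\begin{thm}\label{thm:main}
For every $N\geq 5$, there exists an autonomous Hamiltonian of class $C^\infty$
on $\CP^2$ whose time-one map has exactly $N$ periodic points, all of which are
fixed. It can be chosen arbitrarily $C^\infty$-small.
\end{thm}

The positive results known in higher dimension count each fixed point with the
dimension of its local homology as multiplicity. Shelukhin proved this homology
version of the conjecture for a class of manifolds containing $\CP^d$
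\cite{She22}; other proofs are given in \cite{CGG22,All22}. It was extended to
weighted projective spaces by Allais \cite{All23}, to semipositive manifolds
with semisimple quantum homology by Atallah-Lou \cite{AL} and to toric
manifolds by Bai-Xu \cite{BX}; see \cite{BSWX} for recent progress on general
manifolds. These theorems do not detect a fixed point whose local homology
vanishes. On the side of examples, the maps with finitely many periodic points
known so far, including the ergodic ones of \cite{LRS}, have the periodic orbit
data of a rotation (see the discussion in \cite[\S1.1]{CGG26}). The recent
counterexamples to the degenerate Arnol'd conjecture, such as \cite{Jia26},
control fixed points only.

Our construction takes place near one invariant $2$-torus of a rotation, so it
applies to many other spaces. Following \cite{All23}, for positive integers
$\bq=(q_0,\ldots,q_d)$ we write $\CP(\bq)$ for the symplectic reduction of
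$\{\sum q_j|z_j|^2=1\}\subset\C^{d+1}$ by the circle action with weights $\bq$.

\begin{thm}\label{thm:general}
Let $M$ be either $\CP(\bq)$ with $d\geq2$, or a closed connected symplectic
manifold with an effective Hamiltonian action of a torus of dimension at least
$2$ having finitely many fixed points. Let $k$ be the number of fixed points of
the torus ($k=d+1$ for $\CP(\bq)$). For every $N\geq k+2$, there exists a
smooth autonomous Hamiltonian on $M$, arbitrarily $C^\infty$-small, whose
time-one map has exactly $N$ periodic points, all of which are fixed.
\end{thm}

This covers in particular every closed toric $4$-manifold. Since a weighted
projective line is homeomorphic to the sphere, Franks' theorem applies to it,
and we obtain a complete answer for the spaces studied in \cite{All23}.

\begin{cor}
Let $d\geq1$. The statement ``every Hamiltonian diffeomorphism of $\CP(\bq)$
with more than $d+1$ fixed points has infinitely many periodic points'' holds
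if and only if $d=1$.
\end{cor}

The additional fixed points are degenerate, as they must be on $\CP^2$ by
Shelukhin's theorem. Our results therefore leave the homology version of the
conjecture untouched. We do not know whether $N=4$ occurs on $\CP^2$, nor
whether real analytic examples exist.

Both theorems follow from a statement about linear flows. Let $\mathcal D$ be
the set of $\alpha\in\R$ such that $\inf_{k\geq1}k\log^2(2k)\|k\alpha\|>0$,
where $\|\cdot\|$ is the distance to $\Z$. It has full measure. For $L>0$, set
\[
\T_L:=\R^2/\big(\Z(0,L)+\Z(L,-L\alpha)\big),
\]
with coordinates $\xi=(t,x)$. We consider Hamiltonians $H(\xi,\eta,y)$ on
$\T_L\times\R\times\C$, with $y=y_1+iy_2$. Here $\eta$ and $y_1$ are the
momenta conjugate to $t$ and $x$, while $y_2$ is a parameter, needed only when
$\dim M>4$. The flow of $H=\eta$ is the irrational flow $\p_t$.

\begin{thm}\label{thm:plug}
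Let $\alpha\in\mathcal D$ and let $r\geq1$ be an integer. There exists a smooth
function $H$ on $\T_1\times\R\times\C$, equal to $\eta$ outside a compact set,
such that:
\begin{enumerate}[(i)]
\item $\p_\eta H>0$ except at $r+1$ points, which lie in $\{y=0\}$ and are
critical points of $H$;
\item the Hamiltonian flow of $H$ has no non-constant periodic orbit.
\end{enumerate}
\end{thm}

Let us describe the proof. Orbits passing near a rest point are delayed. We
must arrange that the mean delay vanishes exactly on every nearby invariant
torus, since a twist would create periodic orbits. Simply slowing down the
flow, as in Stepanoff's example \cite{Ste36}, gives an infinite mean delay on a
$2$-torus. We use instead rest points of the form
\[
\pm t^2+\eta(t^2+x^2)+V(\eta,y),
\]
with $V$ flat at the origin. Their mean delay is finite and has two singular
parts, one from the elliptic and one from the hyperbolic level curves in the
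$(t,x)$-plane. For a suitable $V$, the sum of these parts over rest points of
both signs is smooth and can be removed. This solves the linearized problem. We
then solve the Hamilton-Jacobi equation to infinite order, using $V$ itself to
cancel the mean error at each step. The flatness of $V$ is what makes these
corrections smooth on phase space, although they are singular functions of the
energy.

Several ideas used here are classical. Pairing a model with its mirror image
goes back to Wilson's plug \cite{Wil66} and its Hamiltonian versions
\cite{Gin97}. Cancelling means by modifying the equation is Moser's method of
counterterms \cite{Mos67}, and we sum the corrections as in Borel's lemma. Slow
regions, and exact correction after a high order approximation, also appear in
the recent counterexample to the Hamiltonian Seifert conjecture \cite{Sei26}.
We do not use any result of these papers.

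\subsection*{Organization of the paper}
Section~\ref{se:prelim} sets up the estimates and treats the cohomological
equation. Section~\ref{se:model} studies the model rest point.
Section~\ref{se:tori} constructs invariant tori up to a flat error. The three
theorems are proved in Section~\ref{se:proof}. Appendix~\ref{se:balanced}
contains the explicit solution of the linearized problem.

\section{Preliminaries}\label{se:prelim}

We fix $\alpha\in\mathcal D$, $r\geq1$, and a smooth even function
$\chi:\R\to[0,1]$ equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. The
symbol $\p_y$ stands for either $\p_{y_1}$ or $\p_{y_2}$.

\subsection{Gauges}
Fix a smooth $\zeta:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on
$[20,\infty)$, with $0\leq\zeta'\leq1/10$. Given a sequence with $J_1\geq16$
and $J_{k+1}\geq16J_k$, define
\[
\mu'(j)=\tfrac1{10}\,2^{-\sum_k\zeta(j-J_k)},\quad \mu(0)=0,\qquad
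m(s):=e^{-\mu(\log(1/s))},\quad m(0):=0 .
\]
We call $m$ a \emph{gauge}, and we set $\nu(s):=m(m(s))^{1/4}$.

The gauge will be chosen at the end of Section~\ref{se:tori}, so it is
essential that our estimates do not depend on it. \emph{Unless the gauge is
said to be fixed, all constants and smallness thresholds are independent of the
gauge and of the parameter $\lambda$ of Section~\ref{se:tori}.} They may depend
on the order of the derivatives considered. We write $X\asymp Y$ if
$C^{-1}Y\leq X\leq CY$, and
\[
X\lesssim_s Y\quad\text{if}\quad |X|\leq C\log^C(2+1/s)\,Y .
\]
The scale $s$ is omitted when it is clear.

The derivatives of $\mu$ are bounded, $|\mu''|\leq\mu'/10$, and
$j^{-1/4}/10\leq\mu'(j)\leq1/10$ for $j\geq1$. Hence, for $a\geq1$,
\begin{gather}
m(s)\leq m(as)\leq a^{1/10}m(s),\qquad |s^km^{(k)}(s)|\leq Cm(s),
\label{eq:g1}\\
s^{1/10}\leq m(s)\leq C\exp\big(-\tfrac1{10}\log^{3/4}(1/s)\big)
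\quad(s\leq1).\label{eq:g2}
\end{gather}
In particular, as $s\to0$, positive powers of $m$ and $\nu$ decay faster than
every negative power of $\log(1/s)$. For $\theta>0$ and $k\geq0$, the function
$m(s)^\theta\log^k(1/s)$ is increasing near $0$, and
\begin{equation}\label{eq:g3}
\int_0^s m(\sigma)^\theta\log^k(1/\sigma)\,\frac{\ud\sigma}{\sigma}
\lesssim_s m(s)^\theta .
\end{equation}
Finally $\mu'\to0$, so that
\begin{equation}\label{eq:g4}
\text{for a fixed gauge, } s=O(m(s)^k)\text{ as } s\to0,\text{ for every }k.
\end{equation}

\subsection{Symbols}
Let $\delta=\delta(y):=\exp(-1/|y|^2)$. Fix a smooth even function $\Delta$
with $\Delta(e)=|e|$ for $|e|\geq2$ and $\max(1,|e|)\leq\Delta(e)\leq2$
otherwise. For $(e,y)\in\R\times\C$, set
\[
D(e,y):=\delta\,\Delta(e/\delta),\qquad D(e,0):=|e| .
\]
Thus $D\asymp|e|+\delta$, and $D=|e|$ when $|e|\geq2\delta$. Let $b(s)$ be a
product of powers of $s$, $m(s)$ and $\nu(s)$. A function $f(e,y)$, smooth away
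from the origin, belongs to $\cS(b)$ if
\[
D^i\p_e^i\p_y^jf\lesssim_D b(D)\quad\text{for all } i,j\geq0 .
\]
For instance $\delta,D\in\cS(D)$ and $m(D)\in\cS(m)$.

\begin{lem}\label{lem:symbols}
\begin{enumerate}[(i)]
\item If $\eps:=D(c,y)$ is small and $|y'-y|\leq\log^{-2}(1/\eps)$, then
$D(c,y')\asymp\eps$. If moreover $|c|\leq\delta(y)$, then
$\delta(y')\asymp\eps$.
\item If $f\in\cS(b)$ and $f\lesssim b\nu^a$ with $a\geq1$, then
$f\in\cS(b\nu^{a-1/2})$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $|\p_y\log\delta|\leq2\log^{3/2}(1/\delta)$, and $D\asymp\delta$
wherever $D$ depends on $y$. So $|\p_y\log D|\leq C\log^{3/2}(1/D)$, and (i)
follows. Thus $D\asymp\eps$ on a box around $(c,y)$ of sides $\eps/C$ and
$\log^{-2}(1/\eps)$. Rescale this box to unit size and apply
$\|f\|_{C^k}\leq C\|f\|_{C^0}^{1-k/K}\|f\|_{C^K}^{k/K}$ with $K\geq2ak$ to get
(ii).
\end{proof}

\subsection{The cohomological equation}\label{se:cohom}
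Let $L>0$ and let $v(t)$ be smooth with compact support in $(0,L)$. Both are
chosen in Section~\ref{se:torus}. We use the fundamental domain $0\leq t\leq L$,
$|x|\leq L/2$ of $\T_L$. We consider smooth functions $f(\xi,I,c)$ on $\T_L$
with parameters $(c,I)\in(\R\times\C)\setminus0$. At a given parameter, we set
$\eps:=D(c,I)$ and use the operators
\begin{equation}\label{eq:Z}
\sqrt\eps\,\p_x,\qquad \eps\p_t,\qquad \p_I,\qquad
\begin{cases}\eps\p_c&\text{if }|c|\leq\delta(I),\\
c\p_c+v(t)\p_t&\text{if }|c|>\delta(I).\end{cases}
\end{equation}
The number $\eps$ is treated as a constant when these operators are composed.
For $p\in\{1,\infty\}$, we write $f\in\cB^p(b)$ if
$\|Zf\|_{L^p(\T_L)}\lesssim_\eps b(\eps)$ for every composition $Z$ of these
operators, including the empty one.

Let $\la f\ra:=\int_{\T_L}f$, and let $Tf$ be the solution with zero mean of
$\p_tU=f-L^{-2}\la f\ra$. It is given by
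\begin{equation}\label{eq:T}
Tf=u(x)+\int_0^t\big(f-L^{-2}\la f\ra\big)\ud t,\qquad
u(x+L\alpha)-u(x)=f^\sharp(x),
\end{equation}
where $f^\sharp:=\int_0^L(f-L^{-2}\la f\ra)\,\ud t$.

\begin{lem}\label{lem:cohom}
For every bounded $\eps>0$,
\begin{equation}\label{eq:cohom}
\begin{split}
\|u'\|_\infty&\lesssim_\eps\|\p_x^2f^\sharp\|_1+\sqrt\eps\,\|\p_x^3f^\sharp\|_1,\\
\|\p_xTf\|_\infty&\lesssim_\eps\|\p_x^2f\|_1+\sqrt\eps\,\|\p_x^3f\|_1 .
\end{split}
\end{equation}
If $\p_x^2f\in\cB^1(b)$, then $\p_xTf\in\cB^\infty(b)$. If $f\in\cB^1(b)$, then
$\la f\ra\in\cS(b)$.
\end{lem}

\begin{proof}
The points $k\alpha\bmod1$, $0\leq k<2K$, are at mutual distance at least
$1/(CK\log^22K)$. Hence $\sum_{K\leq k<2K}\|k\alpha\|^{-1}\leq CK\log^32K$.
Solving for $u$ by Fourier series gives
\[
\|u'\|_\infty\leq C\sum_{K=1,2,4,\ldots}\log^3(2K)\,
\min\big(\|\p_x^2f^\sharp\|_1,K^{-1}\|\p_x^3f^\sharp\|_1\big).
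\]
Splitting the sum at $K=\eps^{-1/2}$ gives the first inequality. The second
follows because $\sup_x\int_0^L|f_x|\,\ud t\leq\|f_{xx}\|_1$.

The operators \eqref{eq:Z} with constant coefficients commute with $\p_xT$. For
$Z=c\p_c+v\p_t$, we have $Z\p_xTf=\p_xT(Zf+v'f)$, since both sides have zero
mean and the same $t$-derivative. Also $c\p_c\la f\ra=\la Zf+v'f\ra$, and
$|c|\asymp\eps$ when this operator is used. The last two claims follow.
\end{proof}

\section{The model rest point}\label{se:model}

\subsection{Profiles}
Let $P(e,y)$ be defined near $0\in\R\times\C$, with $P(0,0)=0$ and
\begin{equation}\label{eq:P}
P\in\cS(m),\qquad \p_eP>0,\qquad \p_eP\gtrsim m(D)/D .
\end{equation}
Let $V(\cdot,y)$ be the inverse function of $P(\cdot,y)$. Implicit
differentiation gives $\p_\eta^i\p_y^jV\lesssim_D D\,m(D)^{-i}$. By
\eqref{eq:g4}, $V$ is smooth, and flat at the origin. The model Hamiltonian is
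\[
h(\xi,\eta,y):=t^2+\eta|\xi|^2+V(\eta,y),\qquad \xi=(t,x)\in\R^2 .
\]
The origin is a critical point, and $\p_\eta h=|\xi|^2+\p_\eta V>0$ elsewhere.
So the level $\{h=c\}$ is a graph $\eta=w(\xi,y,c)$. The function $w$ is
continuous, and smooth except at $(\xi,y,c)=0$. Explicitly,
\begin{equation}\label{eq:e}
w=P(e,y),\quad\text{where } e=e(\xi,y,c)\text{ solves }\quad
e+|\xi|^2P(e,y)=c-t^2 .
\end{equation}
The time needed to cross the model is $\int\p_cw\,\ud t$. The next proposition,
proved in Appendix~\ref{se:balanced}, says that the singularity of its mean can
be cancelled by that of the mirror image $-w(\xi,y,-c)$.

\begin{prop}\label{prop:balanced}
There exists $P_0$ satisfying \eqref{eq:P}, with $P_0(-\delta,y)=0$ and
$P_0(e,y)=P_0(e,0)$ for $e\leq-101\delta$, which has the following property.
For every small $R>0$, the function
\[
(c,y)\mapsto\int_{|\xi|\leq R}\big((\p_cw)(\xi,y,c)+(\p_cw)(\xi,y,-c)\big)\ud\xi
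\]
extends smoothly across the origin, and near the origin it is bounded
independently of the gauge.
\end{prop}

From now on, a \emph{profile} is a function $P\in\cS(m)$ such that
\[
P=P_0\ \text{ for } e\leq-\delta/2,\qquad
\tfrac12\p_eP_0\leq\p_eP\leq2\p_eP_0 .
\]
Profiles form a convex set and satisfy \eqref{eq:P}. Integrating from $-\delta$
gives $|P|\leq2|P_0|$, and $P\gtrsim m(D)$ for $e\geq-\delta/2$. We work on
$|\xi|,|y|,|c|\leq2R$, where $R<1/4$ is small and does not depend on the
profile; in particular $|w|\leq1/2$. The constants below depend on a profile
only through its bounds in $\cS(m)$.

\subsection{Localization}
In this subsection $e$ is given by \eqref{eq:e}, and
\[
D=D(e,y),\qquad m=m(D),\qquad F:=1+|\xi|^2\p_eP,\qquad \chi_*:=\chi(|\xi|/m).
\]
We confine the influence of the profile by replacing $w$ with
\begin{equation}\label{eq:hw}
\hw:=w+\frac{(1-\chi_*)e}{|\xi|^2},\qquad\text{so that}\qquad
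|\xi|^2\hw=c-t^2-\chi_*e .
\end{equation}
A point $(\xi,y,c)$ is \emph{active} if $|\xi|\leq2m$. Near any other point,
$\hw=(c-t^2)/|\xi|^2$.

\begin{lem}\label{lem:smooth}
The function $\hw-w$ is smooth, including at the origin.
\end{lem}

\begin{proof}
Fix the gauge. Consider $(1-\chi_*)V/|\xi|^2$ as a function of $(\xi,\eta,y)$.
It is smooth for $\xi\neq0$ and supported in $\{m\leq|\xi|\}$. Each of its
derivatives is $\lesssim_D Dm^{-k}$ for some $k$, hence is $O(|\xi|^l)$ for all
$l$ by \eqref{eq:g4}. Since $\p_\eta h\geq|\xi|^2$, each derivative of $w$ is
bounded by a power of $1/|\xi|$. So all derivatives of $\hw-w$ tend to $0$ as
$\xi\to0$.
\end{proof}

Let $\Omega$ be the closed set of active points with $e\geq-101\delta(y)$. If
$e\geq-\delta$, then $P\geq0$, and \eqref{eq:e} gives $e\leq c$. Therefore
\begin{equation}\label{eq:Omega}
D\leq C\,D(c,y)\quad\text{and}\quad|\xi|\leq C\,m(D(c,y))\qquad\text{on }\Omega,
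\end{equation}
with an absolute constant $C$.

\begin{lem}\label{lem:local}
Consider a point with $(c,y)\neq0$. Let $\rho^2:=|\xi|^2+D(c,y)$ and
$\eps\asymp D(c,y)$. Let $X$ be any composition of $\rho\p_x$, $\eps\p_t$,
$\p_y$, $c\p_c+\frac t2\p_t$ and, provided that $\delta(y)\asymp\eps$, of
$\eps\p_c$. Here $\rho$ and $\eps$ are treated as constants.
\begin{enumerate}[(i)]
\item We have $1\leq\p_c\hw\leq2\p_cw$, and
\[
X\hw\lesssim_\rho1,\qquad \p_x^k\hw\lesssim_\rho m(\rho^2)\rho^{-k},\qquad
\p_x^k\p_c\hw\lesssim_\rho\rho^{-2-k}.
\]
\item The function $\p_y\hw$ vanishes outside $\Omega$, and
$X\p_y\hw\lesssim_\eps\Theta_\eps(\xi)$. Here $\Theta_\eps\geq0$ does not
depend on $y$, $c$ or the profile, and
$\|\Theta_\eps\|_1\lesssim_\eps\eps\sqrt{m(\eps)}$.
\item Let $P$ and $P+Q$ be profiles, with $Q\in\cS(m\nu^a)$ and $a\geq0$. For
the profiles $P+\sigma Q$, $0\leq\sigma\leq1$, the function $\p_\sigma\hw$
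vanishes outside $\Omega$, and
$X\p_\sigma\hw\lesssim_\eps\nu(\eps)^a\Theta_\eps(\xi)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:e}, $|c-e|\leq2|\xi|^2$, so $\rho^2\asymp D+|\xi|^2$. Recall also
that $D\leq m^{10}$.

At an inactive point, $\rho\asymp|\xi|$ and
$|\hw|\leq|P|+D/m^2\lesssim_\rho m(\rho^2)$. Moreover
$\p_cw=(|\xi|^2+1/\p_eP)^{-1}$, with $1/\p_eP\lesssim_D m^9$. All claims follow
from the formula $\hw=(c-t^2)/|\xi|^2$.

At an active point, $\rho\leq Cm$. By \eqref{eq:g2}, powers of $\log(1/D)$ are
then bounded by powers of $\log(1/\rho)$, hence by powers of $\log(1/\eps)$.
Regard
\[
\Phi:=e+|\xi|^2P(e,y)+t^2-c
\]
as a function of independent variables $(e,\xi,y,c)$, and put
$K:=D+|\xi|^2m$. We claim that
\[
X(D\p_e)^i\Phi\lesssim K,\qquad D\p_e\Phi=DF\gtrsim K .
\]
The second estimate is \eqref{eq:P}. For the first, $X|\xi|^2=O(\rho^2)$ and
$\rho^2m\leq CK$, which takes care of $|\xi|^2P$. Next, $X(t^2-c)$ is a linear
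combination of $t^2-c$, $\eps t$, $\eps^2$ and, if $\eps\p_c$ occurs, $\eps$.
We have $t^2-c\lesssim K$ by \eqref{eq:e}, and $\eps|t|+\eps^2\leq C\rho^2m$.
If $\eps\p_c$ occurs, then $\eps\leq C\delta\leq CD$. This proves the claim.

Differentiating $\Phi=0$ repeatedly now gives $Xe\lesssim D$. Consequently
$X[f(e,y)]\lesssim b(D)$ for $f\in\cS(b)$, and $X(1/F)\lesssim1/F$. Where
$m\leq|\xi|\leq2m$, we have $\rho\asymp m$, so $X\chi_*\lesssim1$, and likewise
for $D\p_e\chi_*$ and $\p_y\chi_*$. Thus $X\hw\lesssim m+D/m^2\lesssim
m(\rho^2)$. Differentiating \eqref{eq:e} and \eqref{eq:hw} yields
\begin{equation}\label{eq:var}
\begin{gathered}
\p_c\hw=\frac{\p_eP}{F}+\frac{1-\p_e(\chi_*e)}{|\xi|^2F},\qquad
\p_y\hw=\p_e(\chi_*e)\frac{\p_yP}{F}-\frac{e\,\p_y\chi_*}{|\xi|^2},\\
\p_\sigma w=\frac QF,\qquad \p_\sigma\hw=\p_e(\chi_*e)\frac QF,
\end{gathered}
\end{equation}
where the derivatives on the right are taken in the variables $(e,\xi,y)$. The
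first term of $\p_c\hw$ is $\p_cw=(|\xi|^2+1/\p_eP)^{-1}$, which is at least
$2$ and is $\lesssim\rho^{-2}$. The second is supported in $|\xi|\geq m$ and is
smaller than the first by a factor $\lesssim D/m^3\leq D^{7/10}$. Applying $X$
preserves these upper bounds. This proves (i) if $R$ is small.

Where $e<-101\delta$, neither $P$ nor $D$ depends on $y$, and $Q=0$. This gives
the claims about supports. On $\Omega$, formulas \eqref{eq:var} give
$X\p_y\hw\lesssim m/F$ and $X\p_\sigma\hw\lesssim\nu(D)^am/F$. By
\eqref{eq:Omega} and \eqref{eq:e}, on $\Omega$ we have
\[
\frac mF\lesssim\frac1{1/m+|\xi|^2/D}\leq\frac{C\eps}{\eps/m(\eps)+x^2},
\qquad |t|\lesssim\sqrt\eps+\sqrt{m(\eps)}\,|x| .
\]
Let $\Theta_\eps$ be $\eps/(\eps/m(\eps)+x^2)$ on the part of $\{|x|\leq1\}$
defined by the last inequality, and $0$ elsewhere. Integrating first in $t$
gives $\|\Theta_\eps\|_1\lesssim\eps\sqrt{m(\eps)}$.
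\end{proof}

\subsection{The model on the torus}\label{se:torus}
Fix a compactly supported smooth function $\kappa(c)$ vanishing near $0$, with
$\kappa'\geq-1/2$ on $\R$ and $\kappa'\geq2|\chi'(c/R)|/R$ on $[-2R,2R]$. Set
\[
\Pi[P]:=\chi(|\xi|/R)\,\chi(|y|/R)\big(\chi(c/R)(\hw-c)+\kappa(c)\big).
\]
This function has compact support, is even in $x$, and equals $\hw-c$ near the
origin. It satisfies $\p_c\Pi\geq-1/2$ and the three displayed estimates of
Lemma~\ref{lem:local}(i). Define
\[
\Xi(c,y):=r\int\big(\Pi[P_0](\xi,y,c)-\Pi[P_0](\xi,y,-c)\big)\ud\xi .
\]
By Proposition~\ref{prop:balanced} and Lemma~\ref{lem:smooth}, $\p_c\Xi$
extends smoothly across the origin. As $\Xi$ is continuous and vanishes for
$c=0$, it is smooth. The same proposition and Lemma~\ref{lem:local}(i) give
$\p_c\Xi\leq C$.

Let $t_0:=r$ and $t_i:=2r+i$ for $1\leq i\leq r$. The points $\xi_i:=(t_i,0)$
are called the \emph{centres}. Choose $L\geq10r$ with $4L^{-2}\p_c\Xi\leq1/2$.
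Choose a smooth function $\beta(t)$ supported in $(L/2,L)$, with
$0\leq\beta\leq4L^{-2}$ and $\la\beta\ra=1$. For two profiles $P_\pm$, define
on $\T_L\times\C\times\R$
\begin{equation}\label{eq:W}
\begin{split}
W(\xi,y,c):=c&+\Pi[P_+]\Big(\frac{t-t_0}r,x,y,c\Big)\\
&-\sum_{i=1}^r\Pi[P_-](t-t_i,x,y,-c)-\beta(t)\,\Xi(c,y).
\end{split}
\end{equation}
The $r+2$ added terms have disjoint supports, so $\p_cW\geq1/2$. The function
$W$ is smooth except at the points $(\xi_i,0,0)$. We take $v(t)=(t-t_i)/2$ near
the support of the $i$-th copy of $\Pi$. Then Lemma~\ref{lem:local} applies to
the operators \eqref{eq:Z} near every centre. In particular, by
Lemma~\ref{lem:cohom},
\begin{equation}\label{eq:Wy}
\p_y\Xi\in\cS(D\sqrt m),\qquad \p_IW(\xi,I,c)\in\cB^1(\eps\sqrt m).
\end{equation}

The next lemma allows us to prescribe the change of the mean of $W$.

\begin{lem}\label{lem:mean}
Let $P_\pm$ be profiles, $a\geq0$, and let $\tau\in\cS(D\sqrt m\,\nu^a)$ be
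supported in $\{D\leq s\}$ with $s$ small. There exist $Q_\pm\in\cS(m\nu^a)$
supported in $\{D\leq s,\ e\geq-\delta/2\}$ with the following property. If
$P_\pm+Q_\pm$ are profiles and $W'$ is the associated function, then
\[
\la W'-W\ra(c,I)-\tau(c,I)\lesssim_\eps\eps\sqrt{m(\eps)}\,\nu(\eps)^{a+1},
\qquad\eps=D(c,I).
\]
\end{lem}

\begin{proof}
Let $\chi_+$ be smooth and zero on $(-\infty,-1/2]$, with
$\chi_+(z)+\chi_+(-z)=1$. Put
$\tau_\pm(c,y):=\pm r^{-1}\chi_+(c/\delta)\tau(\pm c,y)$. These functions are
in the same class as $\tau$, and $\tau(c,y)=r\tau_+(c,y)-r\tau_-(-c,y)$. By
\eqref{eq:W}, it suffices to change $\int\Pi[P_\pm]\,\ud\xi$ by $\tau_\pm$, up
to the stated error. We treat $P=P_+$; the other case is identical.

For $e\geq-\delta$, let $\psi:=\arsinh\sqrt P$, and define $Q$ by
\[
P+Q=\sinh^2\big(\psi+\p_e\tau_+/2\pi\big).
\]
On $\{e\geq-\delta/2\}$ we have $P\gtrsim m$, so $\psi\in\cS(\sqrt m)$ there,
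and $Q\in\cS(m\nu^a)$. Equation \eqref{eq:e} defines the positive part $w^+$ of
$w$ for all $\xi\in\R^2$. It is supported in the strip $t^2\leq c+\delta$. For
$\eta>0$, the set $\{w>\eta\}$ is the ellipse
$(1+\eta)t^2+\eta x^2<c-V(\eta,y)$. Hence, for $c\geq-\delta$,
\[
\int_{\R^2}w^+\ud\xi=\pi\int_0^{P(c,y)}\frac{c-V(\eta,y)}{\sqrt{\eta(1+\eta)}}
\,\ud\eta=2\pi\int_{-\delta}^c\psi(e,y)\,\ud e .
\]
Replacing $P$ by $P+Q$ changes this integral by exactly $\tau_+(c,y)$, and it
does not change $w$ where $w\leq0$.

It remains to compare $\p_\sigma\Pi$ with $\p_\sigma w$ along $P+\sigma Q$. We
may assume that $\eps$ is small. By \eqref{eq:var}, they differ only where
$|\xi|\geq m(D)$ and $e\geq-\delta/2$. There,
\[
D^{3/10}\leq m(D)^3\lesssim_D|\xi|^2P\leq c-e\leq C\eps,
\]
so $D\leq C\eps^3$. Since $D^{1/10}\leq\min(1,|\xi|)$, the difference is at most
\[
C|Q|/F\leq C\nu(\eps)^aD^{9/10}|\xi|^{-2}
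\leq C\nu(\eps)^a\eps^2\min(1,|\xi|)\,|\xi|^{-2}.
\]
Its integral over the strip is at most $C\eps^2\nu(\eps)^a$, and
$\eps\leq\sqrt{m(\eps)}\,\nu(\eps)$ by \eqref{eq:g2}.
\end{proof}

\section{Invariant tori}\label{se:tori}

Let $\lambda\geq0$ be small. We look for functions $U(\xi,I,c)$ on $\T_L$ that
nearly solve the Hamilton-Jacobi equation $E=0$, where
\begin{equation}\label{eq:E}
E:=W(\xi,I+\lambda U_x,c)-c-U_t .
\end{equation}
In estimates for functions of $(\xi,I,c)$, we now write $\eps=D(c,I)$,
$m=m(\eps)$ and $\nu=\nu(\eps)$, and $\lesssim$ refers to the scale $\eps$.

\subsection{The first approximation}
Let $W^0$ be the function \eqref{eq:W} for $P_+=P_-=P_0$. By the choice of
$\Xi$, the function $f:=W^0(\xi,I,c)-c$ has zero mean. Set $U^0:=Tf$.

\begin{lem}\label{lem:first}
We have $U^0_x\in\cB^\infty(1)$ and $|\p_IU^0_x|\leq C$. Moreover
$|U^0_x|\leq Cm(x^2+\eps)^{1/4}$ everywhere, and $|U^0_x|\leq Cm(\eps)^{1/4}$
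on $\supp\beta$.
\end{lem}

\begin{proof}
Since $\int\rho^{-2}\ud\xi\lesssim1$, Lemma~\ref{lem:local}(i) gives
$\p_x^2f\in\cB^1(1)$. By \eqref{eq:Wy}, $\p_x^2\p_If\in\cB^1(\sqrt m)$. The
first two claims follow from Lemma~\ref{lem:cohom}.

For the others, we may assume that $\eps$ is small. Up to an additive constant,
\[
f^\sharp(x)=r\int\big(\Pi[P_0](t,x,I,c)-\Pi[P_0](t,x,I,-c)\big)\ud t .
\]
Let $s^2:=x^2+\eps$ and $k\in\{2,3\}$. Estimating the two terms separately
gives $\p_x^kf^\sharp\lesssim m(s^2)s^{1-k}$. For $x^2\geq\eps$, integrating
the bound on $\p_x^k\p_c\Pi$ from $-c$ to $c$ gives
$\p_x^kf^\sharp\lesssim\eps|x|^{-1-k}$. We use the first bound for
$x^2\leq\eps/m$ and the second elsewhere. Since $m(2\eps/m)\leq Cm^{9/10}$,
\[
\|\p_x^2f^\sharp\|_1+\sqrt\eps\,\|\p_x^3f^\sharp\|_1\lesssim m^{9/10}.
\]
So in \eqref{eq:T} both $u'$ and $\p_xf^\sharp$ are $O(m^{1/4})$. On
$\supp\beta$, $U^0_x$ is their sum.

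As $\Pi$ is even in $x$, the bounds on $\Pi_x$ and $\Pi_{xx}$ give
$|\Pi_x|\leq C|x|\,m(\rho^2)^{1/2}\rho^{-2}$. By \eqref{eq:g1},
$\int|f_x|\,\ud t\leq Cm(s^2)^{1/2}$. This proves the remaining bound.
\end{proof}

\subsection{The error term}
A \emph{datum} consists of two profiles $P_\pm$ and a function
$g\in\cB^1(\eps m^{1/3})$, supported in $\{|c|,|I|\leq R\}$, such that
\[
|\p_xTg|\leq m^{1/4},\qquad|\p_I\p_xTg|\leq m^{1/4}.
\]
It defines $W$ and $U:=U^0+Tg$, and $U_x\in\cB^\infty(1)$. Its error
\eqref{eq:E} is
\begin{equation}\label{eq:split}
E=\cN+(W-W^0)(\xi,I,c)-g+L^{-2}\la g\ra,
\end{equation}
where $\cN:=W(\xi,I+\lambda U_x,c)-W(\xi,I,c)$.

\begin{lem}\label{lem:error}
There exists $\lambda_0>0$ such that the following holds for
$\lambda\leq\lambda_0$.
\begin{enumerate}[(i)]
\item For every datum, $\cN\in\cB^1(\eps\sqrt m)$ and
$\|\cN\|_1\lesssim\eps\sqrt m\,\nu$.
\item Let $a\geq0$, and let two data satisfy $P'_\pm-P_\pm\in\cS(m\nu^a)$. Then
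$(W'-W)(\xi,I,c)\in\cB^1(\eps\sqrt m\,\nu^a)$. If moreover
$\|U'_x-U_x\|_\infty\lesssim\nu^{a+1}$, then
$\|\cN'-\cN\|_1\lesssim\eps\sqrt m\,\nu^{a+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\omega(\xi):=|U^0_x(\xi)|+m^{1/4}$. This bounded function dominates $|U_x|$
for every datum. We only evaluate $W$ at points with
$|y-I|\leq\lambda\omega(\xi)$.

Suppose first that $\eps\leq\eps_*$, where $\eps_*$ and $\lambda_0$ are small.
Call such a point \emph{relevant} if $\xi\in\supp\beta$, or if it belongs to
the set $\Omega$ attached to one of the centres. At the other points $\p_yW$
and $\p_\sigma W$ vanish with all their derivatives. We claim that at a
relevant point
\begin{equation}\label{eq:relevant}
\omega(\xi)\leq C\nu,\qquad D(c,y)\asymp\eps,\qquad
\delta(y)\asymp\eps\ \text{ if }|c|\leq\delta(I).
\end{equation}
Indeed, $\eps':=\max(\eps,D(c,y))$ is small because $|y-I|\leq C\lambda$. On
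$\Omega$ we have $|x|\leq Cm(\eps')$ by \eqref{eq:Omega}. In both cases
Lemma~\ref{lem:first} gives
\[
|y-I|\leq\omega(\xi)\leq C\nu(\eps')\leq\log^{-2}(1/\eps').
\]
Now apply Lemma~\ref{lem:symbols}(i) at whichever of $(c,I)$ and $(c,y)$
realizes $\eps'$. It gives $\eps'\asymp\eps\asymp D(c,y)$, and
\eqref{eq:relevant} follows. In particular the singular points of $W$ are
avoided. The choice of $\eps_*$ and $\lambda_0$ does not depend on the datum.

By \eqref{eq:relevant}, Lemma~\ref{lem:local} applies at every relevant point,
with the operators \eqref{eq:Z} attached to $(c,I)$. Write
\[
\cN=\lambda U_x\int_0^1(\p_{y_1}W)(\xi,I+s\lambda U_x,c)\,\ud s .
\]
Since $U_x\in\cB^\infty(1)$, the chain rule, Lemma~\ref{lem:local}(ii) and
\eqref{eq:Wy} give $\cN\in\cB^1(\eps\sqrt m)$. The factor $U_x$ is $O(\nu)$
wherever the integral is non-zero. This proves (i).

The first claim of (ii) is Lemma~\ref{lem:local}(iii). For the second, let
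$W^\sigma$ correspond to the segment joining the two pairs of profiles. Then
\begin{align*}
\cN'-\cN={}&\lambda U'_x\int_0^1\!\!\int_0^1
(\p_{y_1}\p_\sigma W^\sigma)(\xi,I+s\lambda U'_x,c)\,\ud s\,\ud\sigma\\
&+W(\xi,I+\lambda U'_x,c)-W(\xi,I+\lambda U_x,c).
\end{align*}
The first line is estimated by Lemma~\ref{lem:local}(iii) and
\eqref{eq:relevant}. The second is estimated by Lemma~\ref{lem:local}(ii),
\eqref{eq:Wy} and the bound on $U'_x-U_x$.

Finally, decrease $\lambda_0$ so that $\eps\geq\eps_*$ implies
$D(c,y)\geq\eps_*/2$. In that range all the functions involved have bounded
derivatives, and $\eps$, $m$, $\nu$ are bounded below. So the estimates hold
there as well.
\end{proof}

\subsection{The iteration}

\begin{prop}\label{prop:iteration}
For every gauge and every $\lambda\leq\lambda_0$, there exists a datum whose
error satisfies $E\in\cB^1(1)$ and
\begin{equation}\label{eq:Ck}
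\|E\|_1\leq C_k\,\nu^k\qquad\text{for all }k,
\end{equation}
with $C_k$ independent of the gauge and of $\lambda$. For a fixed gauge, $E\to0$
as $\lambda\to0$, in $C^\infty$ on compact subsets of $\{(c,I)\neq0\}$.
\end{prop}

\begin{proof}
Let $a_n:=1+n/2$. We construct a sequence of data, with associated functions
$W_n$, $U_n$, $\cN_n$, $E_n$, such that
\begin{equation}\label{eq:ind}
E_n\in\cB^1(\eps\sqrt m),\qquad\|E_n\|_1\lesssim\eps\sqrt m\,\nu^{a_n}.
\end{equation}
For $n=0$ we take $(P_0,P_0,0)$ and use Lemma~\ref{lem:error}(i).

Assume \eqref{eq:ind}. Let $\chi_n:=\chi(D(c,I)/s_n)$, where $s_n\leq2^{-n}$ is
to be chosen. The bounds of $\chi_n$ in $\cS(1)$ do not depend on $s_n$. By
Lemmas~\ref{lem:cohom} and~\ref{lem:symbols}(ii),
\[
\tau_n:=-\chi_n\la E_n\ra\in\cS(D\sqrt m\,\nu^{a_n-1/2}).
\]
Lemma~\ref{lem:mean} provides $Q^n_\pm\in\cS(m\nu^{a_n-1/2})$, supported in
$\{D\leq2s_n\}$, which we add to the profiles. A spare factor $\nu^{1/2}$
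absorbs constants and logarithms, so for $s_n$ small
\begin{equation}\label{eq:c1}
|\p_eQ^n_\pm|\leq2^{-n-2}\p_eP_0,\qquad
|D^i\p_e^i\p_y^jQ^n_\pm|\leq2^{-n}(m\nu^{a_n-1})(D)\quad(i+j\leq n).
\end{equation}
The first inequality, imposed at every step, ensures that we obtain profiles.
Set
\[
Y_n:=(W_{n+1}-W_n)(\xi,I,c),\qquad g_n:=\chi_nE_n+Y_n,
\]
and add $g_n$ to $g$. By Lemma~\ref{lem:local}(iii),
$g_n\in\cB^1(\eps\sqrt m)$ and $\|g_n\|_1\lesssim\eps\sqrt m\,\nu^{a_n-1/2}$.
Interpolation between the $L^1$-norms of $x$-derivatives, followed by
\eqref{eq:cohom}, gives
\[
\|\p_xTg_n\|_\infty\lesssim\sqrt m\,\nu^{a_n-1}\leq\nu^{a_n+1},
\]
where we used $\sqrt m\leq\nu^2$. Also $\p_xTg_n\in\cB^\infty(\sqrt m)$.

None of these bounds depends on $s_n$. Moreover $Y_n$ vanishes unless some
point with $D\leq2s_n$ is active, which forces $\eps\leq Cm(2s_n)^2$. So the
support of $g_n$ shrinks to $\{\eps=0\}$ as $s_n\to0$. We can therefore choose
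$s_n$, independently of the gauge and of $\lambda$, so that in addition
\begin{equation}\label{eq:c2}
\begin{gathered}
\|g_n\|_1\leq2^{-n}\eps\sqrt m\,\nu^{a_n-1},\qquad
\|Zg_n\|_1\leq2^{-n}\eps m^{1/3},\\
|\p_xTg_n|\leq2^{-n-1}\min(m^{1/4},\nu^{a_n}),\qquad
|\p_I\p_xTg_n|\leq2^{-n-1}m^{1/4},
\end{gathered}
\end{equation}
for all compositions $Z$ of at most $n$ operators \eqref{eq:Z}. We thus obtain
a new datum. By \eqref{eq:split}, its error is
\[
E_{n+1}=(1-\chi_n)E_n+(\cN_{n+1}-\cN_n)+L^{-2}\big(\la Y_n\ra-\tau_n\big).
\]
All three terms are in $\cB^1(\eps\sqrt m)$. The first is supported in
$\{\eps\geq s_n\}$, where $\nu$ is bounded below. The other two have $L^1$-norm
$\lesssim\eps\sqrt m\,\nu^{a_n+1/2}$, by Lemmas~\ref{lem:error}(ii)
and~\ref{lem:mean} with $a=a_n-1/2$. This proves \eqref{eq:ind} for $n+1$.

The series $P_0+\sum Q^n_\pm$ and $\sum g_n$ are locally finite away from the
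origin. By \eqref{eq:c1} and \eqref{eq:c2}, they define a datum. Its error is
in $\cB^1(1)$ by \eqref{eq:split} and Lemma~\ref{lem:error}. The same
inequalities allow us to compare it with the $n$-th datum, using
Lemma~\ref{lem:error}(ii) with $a=a_n-1$. This gives
$\|E-E_n\|_1\lesssim\eps\sqrt m\,\nu^{a_n-1}$ for every $n$, hence
\eqref{eq:Ck}.

Finally, fix the gauge and let $\lambda\to0$. Then $E_0=\cN_0\to0$. By
induction, $E_n$, $Q^n_\pm$ and $g_n$ tend to $0$ in $C^\infty$ on compact sets
away from the origin of the parameters. Such a compact set is affected by only
finitely many steps, which proves the last claim.
\end{proof}

\begin{cor}\label{cor:flat}
There exists a gauge for which every partial derivative of $E$ is $O(\eps^k)$
for all $k$, uniformly in $\xi$ and in $\lambda\leq\lambda_0$.
\end{cor}

\begin{proof}
Let $\theta_k:=2^{-k}/10$, and let $n_k\geq4(k+1)/\theta_k^2$ be an integer.
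Since the constants in \eqref{eq:Ck} do not depend on the gauge, we may choose
$J_k\geq\log C_{n_k}$ for all $k$. Suppose $J_k\leq\log(1/\eps)\leq J_{k+1}$.
We have $\mu'\geq\theta_k$ on $[0,J_{k+1}]$, so $\nu\leq\eps^{\theta_k^2/4}$ and
\[
\|E\|_1\leq C_{n_k}\eps^{k+1}\leq\eps^k .
\]
On the other hand, $E\in\cB^1(1)$ and the Sobolev embedding bound each partial
derivative of $E$ by a power of $1/\eps$. We conclude by interpolation on the
product of $\T_L$ with the boxes used in Lemma~\ref{lem:symbols}.
\end{proof}

\section{Proof of the main theorem}\label{se:proof}

\begin{proof}[Proof of Theorem~\ref{thm:plug}]
Fix the gauge of Corollary~\ref{cor:flat} and take the datum of
Proposition~\ref{prop:iteration}.

We first remove the error. For small $\lambda>0$, the differential of
$I\mapsto\lambda U_x$ has norm at most $1/2$, and $U=0$ for large $|I|$ or
$|c|$. Hence
\[
\Psi(\xi,I,c):=(\xi,I+\lambda U_x,c)
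\]
is a diffeomorphism from $\{(c,I)\neq0\}$ onto an open set $\mathcal O$
containing $\{c\neq0\}$. Since $U_x\in\cB^\infty(1)$, the derivatives of
$\Psi^{-1}$ are bounded by powers of $1/\eps$. Let $\widetilde E$ be
$E\circ\Psi^{-1}$ on $\mathcal O$ and $0$ elsewhere. Along a sequence in
$\mathcal O$ converging to a point outside $\mathcal O$, we have $\eps\to0$, so
all derivatives of $\widetilde E$ tend to $0$. Thus $\widetilde E$ is smooth,
and it has compact support.

By Corollary~\ref{cor:flat}, $|\p_c\widetilde E|\leq1/4$ when $\eps$ is below a
threshold independent of $\lambda$. By the last claim of
Proposition~\ref{prop:iteration}, this holds everywhere once $\lambda$ is small
enough. Fix such a $\lambda>0$. Then $\widetilde W:=W-\widetilde E$ satisfies
$\p_c\widetilde W\geq1/4$, equals $c$ outside a compact set, and
\begin{equation}\label{eq:HJ}
c+U_t=\widetilde W(\xi,I+\lambda U_x,c)\qquad\text{for all }(c,I)\neq0 .
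\end{equation}

Define $H_0(\xi,\eta,y)$ by $\eta=\widetilde W(\xi,y,H_0)$. It equals $\eta$
outside a compact set. It is smooth, with $\p_\eta H_0>0$, away from the $r+1$
points where $(\xi,y,H_0)=(\xi_i,0,0)$. Near $(\xi_0,0,0)$, in the coordinates
of the model, $\widetilde W=w+\Gamma$. Here $\Gamma$ is smooth by
Lemma~\ref{lem:smooth}. So the continuous function $H_0$ solves
\[
H_0=h\big(\xi,\eta-\Gamma(\xi,y,H_0),y\big).
\]
Since $h$ is smooth and $\ud h(0)=0$, the implicit function theorem shows that
$H_0$ is smooth and critical at this point. The other centres are treated in
the same way, with $-h(\xi,-\eta,y)$ in place of $h$.

Let $H:=\lambda H_0(\xi,\eta/\lambda,y)$. It satisfies (i) on $\T_L$. Along its
non-constant orbits $t$ increases, and on the level $H=\lambda c$ they satisfy
\[
\frac{\ud x}{\ud t}=-\lambda\p_{y_1}\widetilde W,\qquad
\frac{\ud y_1}{\ud t}=\lambda\p_x\widetilde W .
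\]
Let $c\neq0$. Differentiating \eqref{eq:HJ} in $x$ shows that the tori
$y=I+\lambda U_x$, which fill this level, are invariant. Differentiating it in
$I_1$ shows that $x+\lambda\p_{I_1}U$ is constant along their orbits, lifted to
$\R^2$. On the circle $\{t=0\}\subset\T_L$, the function $\lambda\p_{I_1}U$ has
oscillation at most $L$. So along such a lifted orbit, the values of $x$ at the
instants $t\in L\Z$ differ by at most $L$.

Now consider a non-constant periodic orbit, on any level. It crosses this
circle transversally, and $\{H\neq0\}$ is dense. By continuous dependence on
initial conditions, its lift satisfies the same bound. But over one period the
lift is translated by $(kL,L(l-k\alpha))$ for some integers $k\geq1$ and $l$.
As $\alpha$ is irrational, $x$ is unbounded at these instants, a contradiction.
This proves (ii).

For $A>0$, the Hamiltonian $A^{-1}H(L\xi,A\eta,Ay)$ on $\T_1\times\R\times\C$
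has the same orbits as $H$, up to rescaling. This proves the theorem. Taking
$A$ large, we may also assume that $H-\eta$ is supported arbitrarily close to
$\{\eta=y=0\}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
Theorem~\ref{thm:main} is the case $\bq=(1,1,1)$ of Theorem~\ref{thm:general}.

We start from a rotation. On $\CP(\bq)$, let $H_a:=\pi\sum_{j=1}^da_j|z_j|^2$,
with $1,a_1,\ldots,a_d$ rationally independent. The periodic points of its
time-one map are the $d+1$ coordinate points. Normalizing $z_0>0$ identifies
$\{z_0\neq0\}$ symplectically with the quotient of an open ellipsoid of $\C^d$
by a finite diagonal group $G$.

If $M$ is a manifold with a torus action, let $H_a$ be a generic component of
the moment map. The periodic points of its time-one map are the $k$ fixed
points of the torus. In an equivariant Darboux chart at one of them, $H_a$ has
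the same form as above, up to a constant, and we let $G$ be trivial. The action
is effective, so we may assume that the weights of $z_1$ and $z_2$ are linearly
independent. In both cases we can thus choose the ratio $a_1:a_2$ outside any
given null set.

On $\{z_1z_2\neq0\}$, use the actions $\pi|z_1|^2$, $\pi|z_2|^2$ and the
conjugate angles in $\R^2/\Z^2$. The quotient of this torus by $G$ is
$\R^2/\Lambda$, for a lattice $\Lambda$ with basis $(v_1,v_2)$. We may assume
that $(a_1,a_2)=b(v_1+\alpha v_2)$ with $b\neq0$ and $\alpha\in\mathcal D$. The
map $(t,x)\mapsto t(v_1+\alpha v_2)+xv_2$ identifies $\T_1$ with
$\R^2/\Lambda$. Let $(\eta,y_1)$ be the conjugate momenta, centred at a small
positive value of the two actions, and let $y_2:=\sum_{j\geq3}|z_j|^2$. Then
\[
H_a=b\eta+\pi\sum_{j\geq3}a_j|z_j|^2+\text{const}.
\]
Take $H$ from Theorem~\ref{thm:plug} with $r=N-k-1$, and with $H-\eta$
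supported in $K:=\{|\eta|,|y|\leq s\}$ for a small $s$. Then
$H':=H_a+b(H-\eta)$ is a smooth function on $M$.

The complement of $K$ is invariant under the flow of $H_a$, and $H'=H_a$ there.
So it contains exactly $k$ periodic points of the time-one map of $H'$, and $K$
is invariant. In $K$, the functions $|z_j|$ with $j\geq3$ are first integrals,
and $(\xi,\eta,y)$ follows the flow of $bH$. A periodic point in $K$ therefore
lies over one of the $r+1$ rest points of $H$. It has $y_2=0$, so $z_j=0$ for
$j\geq3$. There is exactly one such point of $M$ over each rest point, and it
is a critical point of $H'$. Hence the time-one map of $H'$ has exactly
$k+r+1=N$ periodic points, all of them fixed. The same holds for $H'/n$, for
every integer $n\geq1$, which gives arbitrarily $C^\infty$-small examples.
\end{proof}

\appendix

\section{Construction of the balanced profile}\label{se:balanced}

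This appendix proves Proposition~\ref{prop:balanced}. We choose $P_0$
explicitly where it is negative, and then solve for its positive part.

\subsection{The negative part}
Fix a smooth concave function $\vartheta$ with $\vartheta(z)=z$ for $z\leq1/2$
and $\vartheta(z)=1$ for $z\geq3/2$. For $s\geq0$, set
\[
\phi(s,y):=\sqrt{m(s+\delta)}\;\vartheta\left(\frac14
\sqrt{\frac{s\,m(\delta)}{\delta\,m(s+\delta)}}\right),\qquad
\phi(s,0):=\sqrt{m(s)} .
\]
By \eqref{eq:g1}, $\phi=\sqrt{m(s+\delta)}$ for $s\geq100\delta$. For
$s\leq4\delta$, we have $\phi=2f_0\sqrt s$, where
$f_0:=\frac18\sqrt{m(\delta)/\delta}$. Let $f:=\sqrt s\,\p_s\phi$. When
$y\neq0$, we extend $f$ by the constant $f_0$ to $s\leq0$.

The function $f$ is non-increasing in $s$; equivalently, $\phi$ is a concave
function of $\sqrt s$. Indeed, for $s\geq3\delta$,
\[
s\p_s\log\Big(\sqrt s\,\p_s\sqrt{m(s+\delta)}\Big)
=\frac12-\frac s{s+\delta}\Big(1-\frac{\mu'}2+\frac{\mu''}{\mu'}\Big)<0,
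\]
so $\sqrt{m(s+\delta)}$ is concave in $\sqrt s$ there. It remains to note that
$(p,q)\mapsto q\vartheta(p/q)$ is concave and non-decreasing in both variables.
From the formula for $\phi$, and from $f(s)\geq f(s+100\delta)$, we get
\begin{equation}\label{eq:f}
(s+\delta)^i\p_s^i\p_y^jf\lesssim\sqrt{\frac{m(s+\delta)}{s+\delta}}
\lesssim f\qquad(s\geq0),
\end{equation}
at the scale $s+\delta$.

Let $e_*:=(\pi/2)^{20}$, so that $\sqrt{m(e_*)}=\pi/2$, and define
\[
P_0(e,y):=-\sin^2\phi(-\delta-e,y)\qquad\text{for }-e_*\leq e\leq-\delta .
\]
This does not depend on $y$ for $e\leq-101\delta$. For
$-5\delta\leq e\leq-\delta$, it equals
\begin{equation}\label{eq:entire}
\sinh^2\big(2f_0\sqrt{e+\delta}\big),
\end{equation}
which is an entire function of $f_0^2(e+\delta)$. Hence $P_0\in\cS(m)$ on this
side. Since $\phi\geq2f\sqrt s$, we also have
$\p_eP_0=\sin(2\phi)f/\sqrt s\gtrsim f^2\gtrsim m/D$ near the origin.

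Write $e(\phi,y):=V(-\sin^2\phi,y)$ for $0\leq\phi\leq\pi/2$. This function
depends on $y$ only for $\phi\leq\sqrt{m(101\delta)}$, and in that range
\begin{equation}\label{eq:ephi}
\delta\leq|e(\phi,y)|\leq101\delta,\qquad\p_y^je(\phi,y)\lesssim_\delta\delta .
\end{equation}

\subsection{The positive part}
With $z:=-\delta-c$, define
\[
A(c,y):=\int_0^\infty\frac{f(z)-f(s)}{s-z}\,\frac{\ud s}{\sqrt s}
\quad(c\leq0),\qquad
G(c,y):=\int_0^\infty\frac{f(s)}{s-z}\,\frac{\ud s}{\sqrt s}
\quad(c>-\delta).
\]
Since $f$ is non-increasing, $A\geq0$. The principal value of
$\int_0^\infty s^{-1/2}(s-z)^{-1}\ud s$ is $0$ for $z>0$ and $\pi|z|^{-1/2}$
for $z<0$. Therefore
\begin{equation}\label{eq:pv}
\operatorname{p.v.}\int_0^\infty\frac{\p_s\phi\,\ud s}{c+\delta+s}=
\begin{cases}-A&\text{if }c<-\delta,\\ G&\text{if }c>-\delta,\end{cases}
\end{equation}
and $G+A=\pi f_0/\sqrt{c+\delta}$ for $-\delta<c\leq0$.

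We have $A\in\cS(\sqrt m/D)$ on $\{c\leq0\}$, where $D=D(c,y)$. To see this,
differentiate under the integral and use \eqref{eq:f} on three ranges. For
$s\geq2\max(z,4\delta)$, the denominator is comparable to $s$. For $s\leq z/2$
and $z\geq4\delta$, it is comparable to $D$, and we use \eqref{eq:g3}. On the
remaining range $s+\delta\asymp D$, and we bound the divided difference by
derivatives of $f$. In the same way $G\in\cS(\sqrt m/D)$ on
$\{c\geq-\delta/2\}$, where the denominator is comparable to $s+D$. There we
also have $G\geq\phi(D,y)/3D\gtrsim\sqrt m/D$.

Now set
\[
B(c,y):=\big(1-\chi(4c/\delta)\big)A(-|c|,y),\qquad
\psi(c,y):=\frac1\pi\int_{-\delta}^c(G+B)\,\ud c,
\]
and $P_0:=\sinh^2\psi$ for $e\geq-\delta$. The function $B$ is non-negative,
\emph{even} in $c$, and equal to $A$ for $c\leq-\delta/2$. Thus
$\psi=2f_0\sqrt{c+\delta}$ on $[-\delta,-\delta/2]$, and $P_0$ is given by
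\eqref{eq:entire} on both sides of $-\delta$. On $\{c\geq-\delta/2\}$, the
bounds above and \eqref{eq:g3} give $\psi\in\cS(\sqrt m)$,
$\p_c\psi\gtrsim\sqrt m/D$ and $\psi\gtrsim\sqrt m$. So $P_0$ satisfies the
estimates \eqref{eq:P}.

We must still check that $\psi$ is smooth across $y=0$ for $c>0$. For
$|c|\geq200\delta$, write the integral \eqref{eq:pv} in the variable $\phi$.
By \eqref{eq:ephi}, for $j\geq1$ the functions $c^i\p_c^i\p_y^jG$ and
$c^i\p_c^i\p_y^jB$ are $\lesssim_\delta\delta\sqrt{m(\delta)}/c^2$. Integrating
from $200\delta$ to $c$ gives $\p_y^j\psi\lesssim_\delta\sqrt{m(\delta)}$. So
all derivatives of $\psi$ involving $y$ tend to $0$ as $y\to0$. The others
converge to their values at $y=0$ by dominated convergence.

\subsection{The mean delay}
Write $\xi=\sqrt s\,(\cos\theta,\sin\theta)$ and $\eta_\theta:=-\cos^2\theta$.
Then $w$ solves
\[
s(w-\eta_\theta)+V(w,y)=c,\qquad\text{so}\qquad
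\p_cw=-\p_s\log|w-\eta_\theta| .
\]
At $s=0$, we have $w=P_0(c,y)$. At $s=R^2$, we have
$w-\eta_\theta=(c-V(\eta_\theta,y))/(R^2+V_\theta)$, where $V_\theta$ is the
divided difference of $V(\cdot,y)$ between $w$ and $\eta_\theta$. The function
$V_\theta$ is non-negative, smooth in $(c,y)$ uniformly in $\theta$, and
bounded independently of the gauge. Hence, for almost every $\theta$,
\[
\int_0^{R^2}\p_cw\,\ud s=\log|P_0(c,y)+\cos^2\theta|
-\log|c-V(\eta_\theta,y)|+\log(R^2+V_\theta).
\]
We integrate against $\ud\theta/2$. By Jensen's formula, the first term
contributes $2\pi\psi-2\pi\log2$, where $\psi$ is extended by $0$ to
$c\leq-\delta$. So, up to a function that is smooth and bounded independently
of the gauge, $\int_{|\xi|\leq R}\p_cw\,\ud\xi$ equals
\[
\mathfrak m(c,y):=2\pi\psi(c,y)-2\int_0^{\pi/2}\log|c-e(\phi,y)|\,\ud\phi .
\]
In particular $\mathfrak m$ is smooth away from the origin. Let $y\neq0$. By
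\eqref{eq:pv} and the definition of $\psi$, on both sides of $c=-\delta$,
\[
\p_c\mathfrak m=2B(c,y)+2\int_{e_*}^\infty\frac{\ud\sqrt{m(\sigma)}}{c+\sigma}.
\]
The last term is smooth in $c$, and depends neither on $y$ nor on the gauge.
Since $B$ is even, the function $\mathfrak m(c,y)+\mathfrak m(-c,y)$ differs
from $2\mathfrak m(0,y)$ by a fixed smooth function of $c$.

It remains to examine $\mathfrak m(0,y)$. Since $\phi^2\leq m(|e(\phi,y)|)$,
\eqref{eq:g2} gives $|\log|e(\phi,y)||\leq C(1+|\log\phi|)^{4/3}$. So
$\mathfrak m(0,y)$ is bounded independently of the gauge, and it has a limit as
$y\to0$. By \eqref{eq:ephi} and the bounds on $\psi$, its $y$-derivatives of
positive order are $\lesssim_\delta\sqrt{m(\delta)}$, which tends to $0$ with
$y$. Hence $\mathfrak m(0,y)$ is smooth at $y=0$. This proves
Proposition~\ref{prop:balanced}.\qed

\end{document}
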